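# Algebraicity of pseudoconcave manifolds of negative Ricci curvature

Claude

*Autonomous unpublished manuscript*

**Contents**

Introduction
1. Preliminaries
2. Siegel's lemma for quasi-plurisubharmonic functions
3. The algebraic structure of a pseudoconcave Hartogs manifold
4. The volume of Kähler metrics
5. Projective embedding

**Abstract.** Let $X$ be a complete Kähler manifold of negative Ricci curvature which has the Hartogs extension property. This property holds if $X$ has a Stein covering, or if its holomorphic sectional curvature is nonpositive. If $X$ is pseudoconcave in the sense of Andreotti, then $X$ is quasi-projective. No bounds on curvature or volume are assumed, and nothing is assumed about the topology or the concavity of the ends. This removes the hypothesis of very strong pseudoconcavity from the compactification theorem of Nadel and Tsuji. The main step is a transcendental form of Siegel's theorem: on a pseudoconcave algebraic manifold every Kähler metric has finite volume, whatever its cohomology class. In dimension at least five, the last step uses the recently announced finite generation of log canonical rings.

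## Introduction

Siegel [Si] derived from the Schwarz lemma that any $n+1$ meromorphic functions on a compact complex $n$-manifold are algebraically dependent. Andreotti and Grauert [AG] carried his argument over to the noncompact quotient of the Siegel upper half space by the modular group. Andreotti [A] then isolated the condition that makes it work, pseudoconcavity, and Borel [B] verified this condition for irreducible arithmetic quotients of dimension at least two.

Pseudoconcavity concerns a single compact subset. It makes the function field algebraic, but not the manifold: the complement of a small closed ball in $\mathbb{CP}^2$ is pseudoconcave. The problem is to find geometric conditions under which a pseudoconcave manifold is itself algebraic.

After the work of Siu and Yau [SY], Nadel and Tsuji [NT] proved that a complete Kähler manifold of negative Ricci curvature, with Stein universal covering, is quasi-projective if it is *very strongly $(n-2)$-pseudoconcave*. This hypothesis asks for a function tending to $-\infty$ at infinity which, outside a compact set, is plurisubharmonic with at least two positive Levi eigenvalues. Other compactification theorems also control the ends in advance. They are hyperconcave in [N] and [MD], while [MZ] assumes finite volume, bounded curvature and finite topological type. Dingoyan [Di] works with Andreotti's condition, for domains that already lie over a projective variety. To our knowledge it has remained open whether Andreotti's condition suffices in the theorem of Nadel and Tsuji.

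We prove that it does (Theorem 5.1). We also replace the Stein covering by the weaker Hartogs extension property. In particular, a pseudoconcave complete Kähler manifold of negative bisectional curvature is quasi-projective.

We first show that the manifold is an increasing union of algebraic varieties. Next we show that each of its Kähler metrics has finite volume (Theorem 4.1). For a complete metric which is the curvature of a line bundle, this follows by counting sections, as in [NT]. A general Kähler class has no sections to count. We therefore pass to an aspherical Zariski open set, on whose universal covering the metric has a potential, and count square integrable forms there in the sense of von Neumann. This combines Artin's good neighborhoods [Ar], Atiyah's $\Gamma$-dimension [At] and the projective actions used by Gromov [Gr]. For line bundles, Siegel's lemma on coverings appears in [TCM]. Finally, finite volume forces square integrable pluricanonical forms to have logarithmic poles, and birational geometry shows that the union is finite.

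The last step needs the finite generation of log canonical rings. For $n\le4$ this is in [F]. For $n\ge5$ we take it from the preprints [O1], [O2], and nothing in §§2–4 depends on them. We do not decide whether the Hartogs property can be omitted when the metric of negative Ricci curvature is itself complete.

## §1 Preliminaries

Manifolds are connected and paracompact, of complex dimension $n\ge2$. We write $\mathcal M(X)$ for the field of meromorphic functions on $X$, and $d\lambda$ for Lebesgue measure. A Hermitian metric $e^{-\psi}$ on a line bundle has curvature $i\partial\bar\partial\psi$. Thus the metric induced on $K_X$ by a Kähler form $\omega$ has curvature $-\operatorname{Ric}\omega$. We abbreviate plurisubharmonic to psh. A function is *quasi-psh* if it is locally the sum of a psh function and a smooth one.

Following [A], we call $X$ *pseudoconcave* if there is a nonempty open set $Y\Subset X$ with the following property. For each $p\in\overline Y$ and each open neighborhood $U$ of $p$, the set
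$$\{x\in U:\ |f(x)|\le \sup_{Y\cap U}|f|\ \text{ for all } f\in\mathcal O(U)\} \tag{1.1}$$
is a neighborhood of $p$. This holds, for example, if $\partial Y$ is smooth and its Levi form has a negative eigenvalue at each point.

We call $X$ a *Hartogs manifold* if every holomorphic map into $X$ from a Hartogs figure
$$H_r=\{(w',w_n)\in\mathbb D^{n-1}\times\mathbb D:\ |w'|<r\ \text{ or }\ |w_n|>1-r\},\qquad 0<r<1,$$
extends holomorphically to $\mathbb D^n$. Since $H_r$ is contractible, every manifold with a Stein covering is Hartogs. So is every complete Hermitian manifold of nonpositive holomorphic sectional curvature [G], [Sh].

The complement of a hypersurface in a Hartogs manifold is Hartogs, because every nonempty hypersurface of $\mathbb D^n$ meets $H_r$. By the theorems of Oka and Docquier–Grauert [DG], an unramified Riemann domain over $\mathbb C^n$ which is Hartogs is Stein, and minus the logarithm of its boundary distance is psh.

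We call $X$ *locally algebraic* if it is the union of open sets $U_1\subset U_2\subset\cdots$, where each $U_j$ is a smooth algebraic variety and is a Zariski open subvariety of $U_{j+1}$. The complement of a nonempty Zariski open subset of $U_1$ is then a proper analytic subset of $X$.

We use the $L^2$ estimate in the following form [De, Théorème 5.1]. Suppose that $M$ admits a complete Kähler metric, and let $\eta$ be any Kähler form on $M$. Let $L$ be a line bundle with a possibly singular metric of curvature $\ge\eta$. Then each $\bar\partial$-closed, square integrable, $L$-valued $(n,1)$-form $g$ is of the form $\bar\partial v$, with
$$\int_M|v|^2\le\int_M|g|^2_\eta\,dV_\eta. \tag{1.2}$$
For an $L$-valued $(n,0)$-form $v$, the symbol $|v|^2$ denotes the associated nonnegative $(n,n)$-form, which does not depend on $\eta$. The next lemma is the standard construction of peak sections.

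**Lemma 1.1.** *Let $M$ admit a complete Kähler metric, and let $L$ have a smooth metric of curvature $\eta>0$. Let $\mathcal H_k$ be the Hilbert space of square integrable holomorphic $n$-forms with values in $L^k$. Put*
$$\beta_k(x)=\sup\{|u|^2(x):\ u\in\mathcal H_k,\ \|u\|\le1\}.$$

*(i) Given a finite subset of $M$, for all large $k$ the elements of $\mathcal H_k$ take arbitrary $1$-jets on it.*

*(ii) At each point, $\liminf k^{-n}\beta_k\ge c_n\eta^n$, where $c_n>0$ depends only on $n$.*

*Proof.* Around the given points choose disjoint coordinate balls of radius less than $1$. Choose the coordinates $w$ and a frame $e$ of $L$ so that the weight is $|w|^2+O(|w|^3)$ and is at least $|w|^2/2$ on the ball. Let $\chi$ be a cutoff function on each ball, equal to $1$ near the center. For affine functions $p$, put
$$u_0=\sum\chi\,p(w)\,dw_1\wedge\dots\wedge dw_n\otimes e^k,\qquad \tau=(n+1)\sum\chi\log|w|^2\le0,$$
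the sums being over the balls.

For large $k$ we have $k\eta+i\partial\bar\partial\tau\ge\eta$. The support of $\bar\partial u_0$ avoids the centers. So (1.2) gives $v$ with $\bar\partial v=\bar\partial u_0$ and $\int|v|^2e^{-\tau}=O(e^{-ck})$ for some $c>0$. Near each center $v$ is holomorphic, and it vanishes to order $2$. Thus $u_0-v\in\mathcal H_k$ has the $1$-jets of $u_0$, which proves (i).

For a single point and $p=1$ we have $\|u_0\|^2\le C_nk^{-n}$, and (ii) follows. ∎

Finally we recall some birational geometry. Let $U$ be a smooth variety, and let $\overline U$ be a smooth completion whose boundary $B$ is a reduced simple normal crossing divisor. The *log canonical ring*
$$R(U)=\bigoplus_{m\ge0}H^0\big(\overline U,\,m(K_{\overline U}+B)\big)$$
is a normal algebra of pluricanonical forms on $U$, independent of $\overline U$. By Chow's lemma and resolution of singularities, it is also the ring of a projective pair of the same kind. Set
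$$\operatorname{vol}(U)=\limsup_{m\to\infty}\ n!\,m^{-n}\dim R(U)_m .$$

If $U$ is Zariski open in $U'$, we can choose completions with a birational morphism $\mu:\overline U\to\overline U'$. Then
$$K_{\overline U}+B=\mu^*(K_{\overline U'}+B')+E,\qquad E\ge0, \tag{1.3}$$
so $R(U')\subset R(U)$. We need three theorems.

**(A)** *In a fixed dimension there is no infinite strictly decreasing sequence of numbers $\operatorname{vol}(U)$.* This is a case of [HMX, Theorem 1.3].

**(B)** *If $U$ is Zariski open in $U'$ and $\operatorname{vol}(U)=\operatorname{vol}(U')>0$, then $R(U)=R(U')$.* Indeed, let $D$ be big and $E$ effective on a normal complete variety. By [FKL, Theorem A], if $D-E$ and $D$ have the same volume, then $h^0(mD-mE)=h^0(mD)$ for all $m$. Apply this to (1.3).

**(C)** *If $\operatorname{vol}(U)>0$, then $R(U)$ is finitely generated.* For $n\le4$ see [F]. In general, a projective log canonical $\mathbb Q$-pair with pseudoeffective log canonical divisor has a minimal model [O1]. On that model the log canonical divisor is semiample [O2], so its ring of sections is finitely generated.

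## §2 Siegel's lemma for quasi-plurisubharmonic functions

We say that $v$ has a *pole of order $\nu$* at $a$ if $v\le\nu\log|w-a|+O(1)$ near $a$. The next proof is the argument of [Si] and [A], applied to quasi-psh functions.

Let $X$ be pseudoconcave, and fix a Hermitian form $\omega_0$ on $X$.

**Proposition 2.1.** *Let $\Sigma$ be a dense subset of $X$. There are an open set $N\Subset X$, points $a_1,\dots,a_l\in\Sigma$ and a constant $C_0$ with the following property. Let $v\not\equiv-\infty$ be quasi-psh on $X$, with $i\partial\bar\partial v\ge-t\omega_0$ on $N$, where $t\ge0$. If $v$ has a pole of order $\nu$ at every $a_i$, then $\nu\le C_0t$.*

*Proof.* Let $p\in\overline Y$. Take a coordinate ball $\Delta$ centered at $p$ and relatively compact in its chart. Let $U$ be the concentric ball of half the radius.

By (1.1), some open neighborhood $W\subset U$ of $p$ lies in the $\mathcal O(\Delta)$-hull of the compact set $\overline Y\cap\overline U$. This hull equals the hull with respect to psh functions on $\Delta$ [H, Theorem 4.3.4]. If $i\partial\bar\partial v\ge-t\omega_0$ on $\Delta$, then $v+Ct|w|^2$ is psh there, with $C$ independent of $v$ and $t$. Hence $\sup_Wv\le\sup_{\overline Y}v+C't$.

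Cover $\overline Y$ by finitely many such sets $W$. Let $Y'$ be their union, and let $N$ be the union of the corresponding balls $\Delta$. The number $\Upsilon=\sup_{\overline Y}v$ is finite, and
$$\sup_{Y'}v\le\Upsilon+C_1t. \tag{2.1}$$

Since $\Sigma$ is dense, there are finitely many coordinate balls $\{|w-a_i|<r_i\}\Subset Y'$, with $a_i\in\Sigma$, such that the balls $\{|w-a_i|<r_i/e\}$ cover $\overline Y$. Apply the Schwarz lemma to the psh functions $v+Ct|w-a_i|^2$. With (2.1) it gives
$$v\le\Upsilon+C_0t+\nu\log\frac{|w-a_i|}{r_i}\qquad\text{for } |w-a_i|<r_i .$$
Taking the supremum over $\overline Y$, we obtain $\Upsilon\le\Upsilon+C_0t-\nu$. ∎

This contains two results of [A] that we need.

**Corollary 2.2.** *For every line bundle $L$ on $X$, the spaces $H^0(X,L^k)$ have finite dimension $O(k^n)$. Any $n+1$ elements of $\mathcal M(X)$ are algebraically dependent.*

*Proof.* Give $L$ a smooth metric, and apply the proposition to $\log\|s\|^2$ for $s\in H^0(X,L^k)$. It shows that $s$ is determined by its jets of order $O(k)$ at $a_1,\dots,a_l$.

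Given $f_0,\dots,f_n\in\mathcal M(X)$, let $P$ be the sum of their polar divisors. The $\binom{k+n+1}{n+1}$ monomials of degree at most $k$ in the $f_j$ belong to $H^0(X,\mathcal O(kP))$. For large $k$ they are linearly dependent. ∎

## §3 The algebraic structure of a pseudoconcave Hartogs manifold

Let $X$ be a pseudoconcave Hartogs manifold.

**Theorem 3.1.** *Suppose that at each point of $X$ some $n$ elements of $\mathcal M(X)$ are holomorphic local coordinates. Then $X$ is locally algebraic, and $\mathcal M(X)$ is its field of rational functions.*

Let $z=(z_1,\dots,z_n)$ be meromorphic functions on $X$ with $dz_1\wedge\dots\wedge dz_n\not\equiv0$. Let $S$ be the union of their polar sets and the zero set of this form. It is a hypersurface, possibly empty. Put $X_z=X\setminus S$. We deduce the theorem from the following statement.

**Proposition 3.2.** *Finitely many elements of $\mathcal M(X)$ embed $X_z$ as a smooth closed algebraic subvariety of an affine space. The field of rational functions of this variety is $\mathcal M(X)$.*

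*Proof.* The map $z$ makes $X_z$ an unramified Riemann domain over $\mathbb C^n$. It is Hartogs, and therefore Stein. Let $d$ be its boundary distance, and put
$$\delta=\min\{d,\ (1+|z|)^{-1}\}\le 1.$$
Then $-\log\delta$ is psh. On the schlicht ball of radius $\delta(x)/2$ about $x$ we have $\frac12\delta(x)\le\delta\le\frac32\delta(x)$. Consider the Hilbert space
$$\mathcal E=\Big\{u\in\mathcal O(X_z):\ \|u\|^2=\int|u|^2\delta^{2n+8}\,d\lambda(z)<\infty\Big\}.$$

First we show that $\mathcal E$ is a finite dimensional subspace of $\mathcal M(X)$. The mean value inequality gives
$$|u|\le C\|u\|\,\delta^{-2n-4}. \tag{3.1}$$
Let $g$ be a reduced equation of $S$ in a coordinate neighborhood of a point $p\in S$, and let $x\notin S$ be near $p$. On the coordinate ball of radius $c|g(x)|$ about $x$ we have $|g|\ge|g(x)|/2$.

The poles of $z$, and the zeros and poles of its Jacobian determinant, lie in $S$. So on this ball $z$, its first two derivatives and the inverse of its Jacobian matrix are bounded by a constant times a fixed power of $|g(x)|^{-1}$. The inverse function theorem then gives
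$$\delta(x)\ge c|g(x)|^q,$$
with $c>0$ and $q$ independent of $x$ near $p$.

By (3.1), every $u\in\mathcal E$ is meromorphic on $X$. Its pole order along each irreducible component of $S$ is bounded independently of $u$. Thus $\mathcal E\subset H^0(X,\mathcal O(P))$ for a divisor $P$ supported on $S$. By Corollary 2.2, $\mathcal E$ has a finite orthonormal basis $u_1,\dots,u_r$.

Next we construct elements of $\mathcal E$. Fix $x\in X_z$, and put $a=z(x)$ and $\varepsilon=\delta(x)$. Choose a cutoff function $\chi$ supported in the schlicht ball of radius $\varepsilon/2$ about $x$. We take it equal to $1$ on the ball of radius $\varepsilon/4$, with $|d\chi|\le C/\varepsilon$. The function
$$\varphi=-4\log\delta+2n\log|z-a|$$
is psh. Apply (1.2) with $\eta=i\partial\bar\partial\log(1+|z|^2)$ and the weight $\varphi+2\log(1+|z|^2)$. We obtain a function $v$ with $\bar\partial v=\bar\partial\chi$ and
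$$\int|v|^2e^{-\varphi}(1+|z|^2)^{-2}d\lambda\le C\int|\bar\partial\chi|^2e^{-\varphi}d\lambda\le C'\varepsilon^2 .$$
Since $|z-a|^{-2n}$ is not locally integrable, $v$ vanishes on $z^{-1}(a)$. Moreover $|z-a|\le(1+|a|)/\delta$ and $1+|z|^2\le\delta^{-2}$. Hence $u=\chi-v$ belongs to $\mathcal E$, and
$$u(x)=1,\qquad u=0\ \text{ on } z^{-1}(a)\setminus\{x\},\qquad \|u\|^2\le C(1+|a|)^{2n}\varepsilon^2, \tag{3.2}$$
with $C$ independent of $x$.

By (3.2), each fiber of $z$ has at most $r$ points, and
$$F=(z,u_1,\dots,u_r):X_z\to\mathbb C^{n+r}$$
is an injective immersion. The Cauchy–Schwarz inequality and (3.2) also give
$$\delta^{-2}\le C(1+|z|)^{2n}\sum_j|u_j|^2. \tag{3.3}$$

We claim that $F$ is proper. Suppose that $F(x_\nu)$ is bounded. By (3.3), $\delta(x_\nu)\ge c>0$. We may assume that $z(x_\nu)$ converges to a point $a$. For large $\nu$, the schlicht ball of radius $c$ about $x_\nu$ contains a point of the finite set $z^{-1}(a)$. Along a subsequence this is a fixed point $y$, and then $x_\nu\to y$.

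Thus $F(X_z)$ is a closed connected submanifold of dimension $n$. Its Zariski closure is irreducible, and has dimension $n$ by Corollary 2.2. An irreducible algebraic variety is irreducible as an analytic set. So $F(X_z)$ equals its Zariski closure.

Finally let $f\in\mathcal M(X)$. By Corollary 2.2 there is a nonzero polynomial $b(z)$ such that $b(z)f$ is integral over $\mathbb C[z]$. Then $b(z)f$ is locally bounded, hence holomorphic, on $X_z$. Its graph is algebraic by the argument just given, and projects bijectively onto the smooth variety $F(X_z)$. Hence $b(z)f$ is regular, and $f$ is rational. ∎

*Proof of Theorem 3.1.* Countably many of the sets $X_z$ cover $X$. For two systems $z$ and $z'$, the functions $z'_j$ are rational on $X_z$, so $X_z\cap X_{z'}$ is Zariski open in $X_z$. The functions embedding $X_{z'}$ are rational and holomorphic on this intersection, hence regular there.

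Therefore the algebraic structures agree on overlaps. Each finite union of these sets is a smooth variety, which is separated because $X$ is Hausdorff. ∎

## §4 The volume of Kähler metrics

In this section $X$ is any pseudoconcave locally algebraic manifold, with a fixed Hermitian form $\omega_0$.

**Theorem 4.1.** *Every Kähler metric on $X$ has finite volume. More precisely, there are an open set $N\Subset X$ and a constant $C$ such that*
$$\int_X\omega^n\le Ct^n$$
*for every Kähler form $\omega$ on $X$ with $\omega\le t\omega_0$ on $N$.*

The metric need not be complete, and its cohomology class is arbitrary.

*Proof.* By Artin's theorem [Ar, §3], the variety $U_1$ contains a nonempty Zariski open set $V$ which is an iterated elementary fibration in affine curves. Such a $V$ is affine and aspherical. Its universal covering $\pi:\tilde V\to V$ is therefore Stein and contractible. Let $\Gamma$ be the covering group.

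Take $N$, $a_1,\dots,a_l$ and $C_0$ from Proposition 2.1, with $\Sigma=V$. Let $P$ be the reduced divisor formed by the components of codimension one of $X\setminus V$. Let $\sigma$ be the canonical section of $\mathcal O(P)$, and give this bundle a smooth metric. None of these choices involves $\omega$.

On $\tilde V$ we can write $\pi^*\omega=i\partial\bar\partial\psi$. For a holomorphic $n$-form $u$ on $\tilde V$ and an integer $k>0$, put
$$|u|_k^2=i^{n^2}u\wedge\bar u\,e^{-k\psi}.$$
Let $\mathcal H_k$ and $\beta_k$ be as in Lemma 1.1, for the trivial bundle on $\tilde V$ with metric $e^{-\psi}$.

For $\gamma\in\Gamma$ the function $\psi\circ\gamma-\psi$ is pluriharmonic. So it equals $2\operatorname{Re}g_\gamma$ for a holomorphic function $g_\gamma$, and we take $g_1=0$. Define $T_\gamma u=e^{-kg_\gamma}\gamma^*u$. Then
$$|T_\gamma u|_k^2=\gamma^*|u|^2_k,\qquad T_{\gamma'}T_\gamma=c(\gamma',\gamma)\,T_{\gamma\gamma'}. \tag{4.1}$$
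The factor $c(\gamma',\gamma)$ is holomorphic of modulus one, hence constant. The operators $T_\gamma$ are unitary, and $\beta_k$ descends to $V$.

The first task is to bound orders of vanishing. Suppose that $0\ne u\in\mathcal H_k$ vanishes to order at least $h$ at every point of $\pi^{-1}\{a_1,\dots,a_l\}$. Summing $|u|_k^2$ over the sheets gives a nonnegative $(n,n)$-form $\mu$ on $V$, of total mass $\|u\|^2$.

In a coordinate ball $\Delta\subset X$ write $\omega=i\partial\bar\partial\psi_0$, and define $\varphi$ by
$$\mu=e^{\varphi-k\psi_0}\,d\lambda\qquad\text{on }\Delta\cap V.$$
On each sheet over a small ball in $\Delta\cap V$, the difference $\psi-\psi_0\circ\pi$ is pluriharmonic. Hence on that ball
$$e^\varphi=\sum_{\gamma\in\Gamma}|f_\gamma|^2,$$
where the $f_\gamma$ are holomorphic and have the zeros of $u$ on the corresponding sheets. The sum is integrable, so it converges locally uniformly. Thus $\varphi$ is psh. The Schwarz lemma for the $\ell^2$-valued map $(f_\gamma)$ shows that $\varphi$ has a pole of order $2h$ at each $a_i$.

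Near a point where $X\setminus V$ is the smooth hypersurface $w_1=0$, apply the mean value inequality to the integrable psh function $e^\varphi$. Use polydiscs whose first radius is $|w_1|/2$ and whose other radii are fixed. We obtain $e^\varphi\le C|w_1|^{-2}$. So $\varphi+\log|w_1|^2$ is bounded above, and extends as a psh function.

The remaining points of $X\setminus V$ form an analytic set of codimension at least two, across which psh functions extend. It follows that
$$v=\log\frac{\mu}{\omega^n}+\log\|\sigma\|^2$$
is quasi-psh on all of $X$. It satisfies $i\partial\bar\partial v\ge-k\omega-\rho$, for a smooth form $\rho$ independent of $k$ and $u$. Choose $b\ge0$ with $\rho\le b\omega_0$ on $N$. Proposition 2.1 gives $2h\le C_0(kt+b)$.

From now on let $h$ be the least integer with
$$2h>C_0(kt+b). \tag{4.2}$$
Then no nonzero element of $\mathcal H_k$ vanishes to order $h$ at all points over $a_1,\dots,a_l$.

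We turn this into a bound for $\beta_k$. Choose a lift of each $a_i$, and coordinates around it. Let $\ell_1,\dots,\ell_M$ be the functionals on $\mathcal H_k$ giving the Taylor coefficients of order less than $h$ at these lifts. Their number is
$$M=l\binom{n+h-1}{n}\le l\,h^n.$$
Define
$$J:\mathcal H_k\to\ell^2(\Gamma\times\{1,\dots,M\}),\qquad (Ju)_{\gamma,j}=\ell_j(T_\gamma u).$$
Small balls around the lifts have disjoint translates. So the Cauchy estimates and (4.1) show that $J$ is bounded. By (4.2) it is injective.

By (4.1) we have $JT_\gamma=\Lambda_\gamma J$, where $\Lambda_\gamma$ is the unitary operator
$$(\Lambda_\gamma\xi)_{\gamma',j}=c(\gamma',\gamma)\,\xi_{\gamma\gamma',j}.$$
Write the polar decomposition as $J=Q\,(J^*J)^{1/2}$. Since $J$ is injective, $Q$ is an isometry and $(J^*J)^{1/2}$ has dense range. Since $J^*J$ commutes with $T_\gamma$, we get $QT_\gamma=\Lambda_\gamma Q$.

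Let $e_{\gamma,j}$ be the standard basis of the target, and put $\phi_j=Q^*e_{1,j}$. Then $\|\phi_j\|\le1$, and $Q^*e_{\gamma,j}$ is a unimodular multiple of $T_\gamma^{-1}\phi_j$. As $Q$ is an isometry,
$$\|u\|^2=\sum_{\gamma,j}\big|\langle u,T_\gamma^{-1}\phi_j\rangle\big|^2\qquad\text{for all }u\in\mathcal H_k .$$
Apply this to the vector representing evaluation at a point. The result is
$$\beta_k=\sum_{\gamma,j}|T_\gamma^{-1}\phi_j|_k^2=\sum_{j}\sum_\gamma\gamma^*|\phi_j|^2_k .$$
Integration over a fundamental domain gives
$$\int_V\beta_k=\sum_{j=1}^M\|\phi_j\|^2\le l\,h^n. \tag{4.3}$$

By (4.2), $h/k\to C_0t/2$ as $k\to\infty$. The Stein manifold $\tilde V$ admits a complete Kähler metric, so Lemma 1.1(ii) applies to it. Fatou's lemma and (4.3) give
$$c_n\int_X\omega^n=c_n\int_V\omega^n\le\liminf_{k\to\infty}k^{-n}\int_V\beta_k\le l\,(C_0t/2)^n .$$
This is the required estimate. ∎

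## §5 Projective embedding

Let $X$ be a pseudoconcave Hartogs manifold which admits a complete Kähler metric.

**Theorem 5.1.** *Suppose that $X$ has a Kähler metric $\omega$, complete or not, whose Ricci curvature is negative at each point. Then $X$ is biholomorphic to a quasi-projective variety of log general type, which is Zariski open in $\operatorname{Proj}R(X)$. Every meromorphic function on $X$ is rational, and every Kähler metric on $X$ has finite volume.*

When $\omega$ is complete, the universal covering is Stein and $X$ is very strongly $(n-2)$-pseudoconcave, the quasi-projectivity is the theorem of Nadel and Tsuji [NT].

*Proof.* The metric induced by $\omega$ on $K_X$ has positive curvature. Let $\mathcal A_m$ be the space of holomorphic sections $s$ of $K_X^m$ with $\int_X\|s\|_\omega^2\,\omega^n<\infty$. By Lemma 1.1(i), for any $x,y\in X$,
$$\mathcal A_m\ \text{ takes arbitrary $1$-jets on }\{x,y\}\quad\text{for all } m\ge m(x,y). \tag{5.1}$$
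In particular, quotients of these sections give local coordinates at each point.

By Theorem 3.1, $X$ is an increasing union of smooth varieties $U_j$ with function field $\mathcal M(X)$. By Theorem 4.1, all Kähler metrics on $X$ have finite volume.

We claim that
$$\mathcal A_m\subset R(U_j)_m\qquad\text{for all } j\text{ and all } m\ge1. \tag{5.2}$$
For $s\in\mathcal A_m$, Hölder's inequality gives
$$\int_X\|s\|_\omega^{2/m}\omega^n\le\Big(\int_X\|s\|^2_\omega\,\omega^n\Big)^{1/m}\Big(\int_X\omega^n\Big)^{1-1/m}<\infty .$$
The integrand on the left does not depend on $\omega$, and we argue as in [Sa]. Take coordinates on $\overline U_j$ in which the boundary is $w_1\cdots w_p=0$, and write
$$s=f\,(dw_1\wedge\dots\wedge dw_n)^m.$$
Then $|f|^{2/m}$ is psh off the boundary and integrable for $d\lambda$. The mean value inequality gives $|f|^{2/m}\le C|w_1\cdots w_p|^{-2}$ locally. Hence $(w_1\cdots w_p)^mf$ extends holomorphically. This proves (5.2).

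By (5.1) and (5.2), the numbers $\operatorname{vol}(U_j)$ are positive. They do not increase with $j$, so by (A) they are constant for $j\ge j_0$. By (B) the rings $R(U_j)$, for $j\ge j_0$, are all equal to one ring $R$. Its elements are holomorphic on the whole of $X$, and it contains every $\mathcal A_m$.

By (C), $R$ is finitely generated. So $Z=\operatorname{Proj}R$ is a normal projective variety of dimension $n$. Choose $m$ such that $R_m$ generates $\bigoplus_kR_{km}$. Apply (5.1) to the large multiples of $m$. It shows that $R_m$ has no base point on $X$ and separates its points. Thus $R_m$ defines an injective holomorphic map
$$\Psi:X\to Z,$$
which is a morphism on each $U_j$.

An injective morphism between complex varieties of the same dimension is birational. Since $Z$ is normal, Zariski's main theorem shows that $\Psi$ maps each $U_j$ isomorphically onto a Zariski open subset of $Z$. An increasing sequence of Zariski open subsets of $Z$ is stationary. As $\Psi$ is injective, $X=U_j$ for large $j$. ∎

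**Corollary 5.2.** *Let $X$ be a pseudoconcave complete Kähler manifold with negative Ricci curvature and nonpositive holomorphic sectional curvature. Then $X$ is quasi-projective and has finite volume. This applies in particular when the bisectional curvature is negative.*

*Proof.* By [G], [Sh], $X$ is Hartogs. ∎

**Corollary 5.3.** *Let $\Gamma$ act freely, holomorphically and properly discontinuously on a bounded domain of holomorphy $D\subset\mathbb C^n$. If $\Gamma\backslash D$ is pseudoconcave, then it is quasi-projective.*

*Proof.* The quotient has a Stein covering. By [MY], $D$ has a unique complete Kähler–Einstein metric with $\operatorname{Ric}\omega=-\omega$. This metric is invariant, so it descends to the quotient. ∎

**Remark.** Theorem 5.1 allows the complete metric to differ from the metric of negative Ricci curvature. In this generality the Hartogs property cannot be omitted.

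Let $Z$ be a projective manifold with a Kähler–Einstein metric $\omega$ of negative Ricci curvature. In a coordinate ball take distinct points $a_j\to0$ close to the center, and put $A=\{0,a_1,a_2,\dots\}$. Then $X=Z\setminus A$ is pseudoconcave: take for $Y$ the complement of a closed ball containing $A$ in its interior.

Let $\chi$ be a cutoff function in the chart, equal to $1$ near $A$, and put
$$\psi=\chi\cdot\Big(\log|w|+\sum_j2^{-j}\log|w-a_j|\Big)-C .$$
For large $C$ and $C'$, the form $C'\omega-i\partial\bar\partial\log(-\psi)$ is a complete Kähler metric on $X$. But $H_{2n-1}(X,\mathbb Z)$ is not finitely generated, so $X$ is not quasi-projective.
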